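# A Doubly Exponential Bound in Birch's Theorem

Claude

*Autonomous unpublished manuscript*

**Abstract.** Over any number field, $r$ forms of odd degrees at most $d$ in at least $(r+1)^{2^{120d^3}}$ variables have a common nontrivial zero. The proof adapts to forms Shelah's method of halving the arity.

**Annotated Content**

0 Introduction

1 Basic Definitions

2 Merging Blocks

3 Halving the Degree

4 The Main Theorem

Classification: Primary 11D72, Secondary 11E76, 05D10

## 0: Introduction

Our result is as follows. Put $B(d)=2^{120d^3}$. Let $K$ be a number field, let $d,r,m\ge1$, and let
$$n\ge\max\{2,r,m\}^{B(d)}.$$
Then any $r$ forms over $K$ of odd degrees $\le d$ in $n$ variables vanish on a common $m$-dimensional subspace of $K^n$. The bound is polynomial in $r$ and $m$, doubly exponential in a power of $d$, and independent of $K$.

This follows from a second theorem, in which the degrees may be even. With the same $n$, there is an injective linear map $K^m\to K^n$ which turns each of the forms into a constant multiple of a power of $x_1^2+\dots+x_m^2$. Both statements are in 4.4.

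The background is this. Birch [Bi57], continuing Brauer [Br45], proved that $r$ forms of odd degrees $\le d$ have a nontrivial zero once there are enough variables. Finding a reasonable bound for that number is an old problem; see [Wo97].

Over $\mathbb Q$, 14 variables suffice for one cubic form [HB07], and $(10r)^5$ suffice for $r$ cubic forms [Sc82], an exponent since lowered by Dietmann. For quintic forms Wooley [Wo97] gave a bound exponential in a power of $r$. For general $d$ he gave an explicit bound [Wo98a], in which the function for one degree is obtained by iterating the function for the previous degree. He called it "not even astronomical". Recently Lampert, Snowden and Ziegler [LSZ25] used relative strength to prove a bound $Ar^B$ over all number fields, with constants $A,B$ that depend on $d$ and are not made explicit.

As far as I know, no bound by a tower of fixed height in $d$ has been given before, even for a single rational form. For comparison, Wooley's bound over $\mathbb Q_p$ is $(rd^2)^{2^{d-1}}$ [Wo98b]. We do not optimize constants, and for cubic forms the known bounds are much better than ours.

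The method comes from Shelah's paper on the polynomial Hales–Jewett theorem [Sh679, §4]. There the dependence of a colouring on coordinates of low multiplicity is removed one index at a time, with the other indices absorbed as parameters. What remains has half the arity. Here a system of forms replaces the colouring. Over a real field we cannot remove the dependence on a block of variables altogether, so we make it go through the sum of their squares. The parameters appear in 3.1 and the halving in 3.4(2). We use the idea of [Sh679], but none of its theorems.

Several other ideas are borrowed.

- Reduction to diagonal equations is the method of [Br45] and [Bi57]. Passing to a well-spanned subsystem is standard for such equations; compare [DL69].
- The analogue of our second theorem over $\mathbb R$ is the Gromov–Milman conjecture, proved without a bound by Dol'nikov and Karasev [DK11]. They average over rotations, following Milman [Mi88].
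- Applying the colourful Carathéodory theorem to orbits is Sarkaria's device [Sa92].
- The recursion "small, large, small" in 3.3 and 4.2 is the one used to build universal trees; see [CDF+19].

**0.1 Notation:**

(a) $K$ is a fixed number field, and forms have coefficients in $K$.

(b) $K_v$ is the completion at a place $v$. For a real place $\sigma$ and a $K$-space $U$, let $U_\sigma=U\otimes_{K,\sigma}\mathbb R$.

(c) $q(x)$ is the sum of the squares of the coordinates of $x$, in any dimension.

(d) Logarithms are to base 2.

**0.2 Quoted results:** We rely on three published theorems.

(1) (Birch [Bi62] for $\mathbb Q$, Skinner [Sk97, Corollary 1] in general; see also [FM17].) Consider $\rho$ forms of degree $a\ge2$ in $n$ variables over $K$. Let $V^*\subseteq\mathbb A^n$ be the locus where their Jacobian has rank $<\rho$. Assume that their zero set has codimension $\rho$, that
$$\operatorname{codim}V^*>\rho(\rho+1)(a-1)2^{a-1},$$
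and that for every place $v$ they have a common zero in $K_v^n$ outside $V^*$. Then they have a common zero in $K^n\setminus\{0\}$.

(2) (Skinner [Sk21].) Over a finite extension of $\mathbb Q_p$, any $\rho$ diagonal forms of degree $a$ in more than $8\rho^2a^2$ variables have a common nontrivial zero.

(3) (Bárány [Ba82].) Let $\Omega_1,\dots,\Omega_\rho\subseteq\mathbb R^\rho$, and let $u$ lie in the convex cone generated by each $\Omega_i$. Then $u$ is a nonnegative combination of some $u_1\in\Omega_1,\dots,u_\rho\in\Omega_\rho$.

## Section 1: Basic Definitions

The induction splits the variables into blocks, so we work with several blocks from the start.

**1.1 DEFINITION:** An *embedding* is an injective linear map $\iota:K^m\to K^n$ such that $q\circ\iota=cq$ for some $c\in K$. We allow $c=0$.

Coordinate inclusions and members of $SO_m(K)$ are embeddings, and a composition of embeddings is an embedding.

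**1.2 DEFINITION:** (1) A *system of width $n$* consists of an ordered list of disjoint blocks $x_1,\dots,x_\ell$ of $n$ variables each, and a finite list of forms, each homogeneous in every block. It has *size $\le N$* if there are at most $N$ blocks and at most $N$ forms. It has *degree $\le D$* if all its forms have total degree $\le D$.

(2) The *multidegree* of a form is the sequence $\alpha=(\alpha_1,\dots,\alpha_\ell)$ of its degrees in the blocks. Its *shape* is the multiset of the nonzero $\alpha_k$, which we call its *parts*. We write
$$\alpha_{\le k}=\alpha_1+\dots+\alpha_k,\qquad \alpha_{\ge k}=\alpha_k+\dots+\alpha_\ell.$$

(3) A *restriction of width $m$* is obtained by choosing embeddings $\iota_k:K^m\to K^n$ and substituting $x_k=\iota_ky_k$ in all the forms.

(4) A form $f$ is *round in block $k$* if $f=q(x_k)^eg$ for some $e\ge0$ and some $g$ not involving $x_k$. It is *round* if it is round in every block.

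The zero form is round, and we discard it whenever it appears. A form of odd degree in block $k$ is round in that block only if it is zero.

**1.3 Observation:** (1) A restriction of a restriction is a restriction. Every system has restrictions of all smaller widths.

(2) Restriction preserves roundness in a given block. It also preserves the multidegree of any form that it does not annihilate.

(3) If $f\ne0$ is round in all blocks $k\in I$, then
$$f=g\prod_{k\in I}q(x_k)^{\alpha_k/2},$$
where $g$ involves none of those blocks. Any restriction which makes $g$ round in a block does the same for $f$. We say that $g$ is obtained by *cancelling* the blocks in $I$.

Proof: Parts (1) and (2) follow from 1.1. For (3), the space of forms of multidegree $\alpha$ is the tensor product of the spaces of forms of degree $\alpha_k$ in $x_k$. Roundness in block $k$ confines the $k$-th factor to the line spanned by $q^{\alpha_k/2}$, or to zero if $\alpha_k$ is odd. Intersect these subspaces over $k\in I$. $\square_{1.3}$

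We now define the function to be estimated.

**1.4 DEFINITION:** (1) A *class* is a set of shapes closed under replacing a part by several positive parts with the same sum. A union of classes is a class.

(2) $\mathcal C(a,h)$ is the class of shapes with sum $\le a$ and all parts $\le h$. Let $\mathcal C(a)=\mathcal C(a,a)$.

(3) For a class $\mathcal P$, let $b(\mathcal P)$ be the least integer $b\ge1$ satisfying $(*)_b$ below, or $\infty$ if there is none.

$(*)_b$ For every $N\ge2$, every system of size $\le N$ and width $\ge N^b$, with all shapes in $\mathcal P$, has a restriction of width $N$ in which all forms are round.

(4) Let $b(a)=b(\mathcal C(a))$.

Clearly $b(\mathcal P)$ increases with $\mathcal P$, and $b(\mathcal C(a,0))=1$.

## Section 2: Merging Blocks

This section contains all the arithmetic. We show that forms of degree $a$ in a single block can be removed from the problem, at the price of multiplying $b$ by a polynomial in the degree.

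**2.1 Fact:** The group $SO_N(K)$ is dense in $\prod_\sigma SO_N(\mathbb R)$, where $\sigma$ runs over the real places.

Proof: We may assume that there is a real place. Every rotation of $\mathbb R^N$ is a product of exactly $2N$ reflections, since we may insert equal pairs. As $K^N$ is dense in $\prod_\sigma\mathbb R^N$, we can approximate the normal vectors of the $i$-th reflections at all $\sigma$ by a single nonzero $z_i\in K^N$. Then $q(z_i)\ne0$, and the product of the reflections with normals $z_i$ is the required approximation. $\square_{2.1}$

**2.2 Claim:** Assume

(a) $a\ge2$, $U$ is a $K$-space of dimension $\rho\ge1$, and $(u_j)_{j\in J}$ is a finite family in $U$;

(b) $J$ has pairwise disjoint subsets $J_1,\dots,J_S$, each indexing a basis of $U$, with $S\ge9\rho^3a^22^a$;

(c) for every real place $\sigma$ there are reals $\lambda_j\ge0$, positive for $j\in J_1$, with $\sum_j\lambda_ju_j=0$ in $U_\sigma$.

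**Then** the equation $\sum_jw_j^au_j=0$ has a solution $w\in K^J\setminus\{0\}$.

Proof: This is a system of $\rho$ diagonal equations, and we check the hypotheses of 0.2(1). The columns of the Jacobian are $aw_j^{a-1}u_j$. So $w\notin V^*$ exactly when the $u_j$ with $w_j\ne0$ span $U$.

A point of $V^*$ therefore has a zero coordinate in each $J_i$. Hence
$$\operatorname{codim}V^*\ge S>\rho(\rho+1)(a-1)2^{a-1}.$$
A component of the zero set of codimension $<\rho$ would lie in $V^*$, so there is no such component.

At a real place, $w_j=\lambda_j^{1/a}$ is a zero outside $V^*$.

Let $v$ be finite or complex, and let $\Gamma=8\rho^2a^2+1$. Any $\Gamma$ indices carry a nontrivial solution over $K_v$. For finite $v$ this is 0.2(2). For complex $v$, take a linear dependence and extract $a$-th roots.

We construct solutions over $K_v$ with disjoint supports, one at a time. Let $H\subseteq U$ be the span of the vectors in the supports so far. If $H\ne U$, take $\Gamma$ unused bases, choose from each a vector outside $H$, and take a nontrivial solution carried by these vectors. This enlarges $H$. There are at most $\rho$ steps, and $\rho\Gamma\le S$, so enough bases are available. The sum of the solutions constructed is a zero outside $V^*$. $\square_{2.2}$

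**2.3 Claim:** Assume

(a) $N\ge2$, $a\ge1$ and $T=N^{15a}$;

(b) for $1\le j\le T$ and $1\le i\le N$, $f_{j,i}$ is a form of degree $a$ on $K^N$, possibly zero.

**Then** there are $\gamma_j\in SO_N(K)$ and $w_j\in K$, with the $w_j$ not all zero, such that for every $i$ the form
$$\sum_{j=1}^Tw_j^af_{j,i}(\gamma_jx)$$
is round.

Proof: Let $W$ be the space of $N$-tuples of forms of degree $a$ on $K^N$, modulo tuples of round forms. Then $\dim W\le R:=N^{a+1}$. The group $G=SO_N(K)$ acts on $W$ by $(\gamma f)(x)=f(\gamma^{-1}x)$. Let $v_j\in W$ be the class of $(f_{j,i})_i$. Up to replacing each $\gamma_j$ by its inverse, we need
$$\sum_jw_j^a\gamma_jv_j=0,\qquad w\ne0.$$

If $a=1$, this follows from $T>R$. Let $a\ge2$, and put
$$S=9R^3a^22^a,\qquad L=(S+R)R.$$
Then $LR\le10a^22^aR^5<2^{5a}N^{10a}\le T$.

*Step 1: finding many bases.* Among the $G$-stable subspaces $U\subseteq W$ which contain $v_j$ for more than $L\dim U$ indices $j$, choose one of least dimension $\rho$. There is such a subspace, because $W$ qualifies. If $\rho=0$, then some $v_j$ is zero, and we take $w$ supported on that index.

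Suppose $\rho\ge1$, and let $H$ be a proper subspace of $U$. Then
$$U'=\{u\in U:Gu\subseteq H\}$$
is a proper $G$-stable subspace of $U$. By minimality it contains $v_j$ for at most $L(\rho-1)$ indices. Hence:

$(*)$ for more than $L$ indices $j$, we have $v_j\in U$ and $\gamma v_j\notin H$ for some $\gamma\in G$.

Since $(S+\rho)\rho\le L$, we can use $(*)$ to build bases one vector at a time, always with a new index. We obtain disjoint sets $J_1,\dots,J_{S+\rho}$ and elements $\gamma_j\in G$ such that each $(\gamma_jv_j)_{j\in J_i}$ is a basis of $U$.

Fix $u_j=\gamma_jv_j$ for $j\in J_1\cup\dots\cup J_S$. If $K$ has real places, we shall choose new $\gamma_j$ for $j$ in $J'=J_{S+1}\cup\dots\cup J_{S+\rho}$.

*Step 2: the real places.* Let $\sigma$ be real. By 2.1, $U_\sigma$ is stable under $SO_N(\mathbb R)$. The Haar average of a form over this group is constant on the unit sphere, and so is round. Thus every orbit in $W_\sigma$ has mean zero.

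For $1\le i\le\rho$, let $\Omega_i$ be the union of the $SO_N(\mathbb R)$-orbits of the $v_j$ with $j\in J_{S+i}$. It spans $U_\sigma$. A linear functional which is nonnegative on $\Omega_i$ has mean zero on each of these orbits, so it vanishes on them, and hence on $U_\sigma$. Therefore the convex cone generated by $\Omega_i$ is all of $U_\sigma$.

By 0.2(3) there are $\lambda_j^\sigma\ge0$ and $\gamma_j^\sigma\in SO_N(\mathbb R)$, for $j\in J'$, such that
$$-\sum_{j\in J'}\lambda_j^\sigma\gamma_j^\sigma v_j=\sum_{j\in J_1}u_j.$$
Here the indices not selected by 0.2(3) are given coefficient zero.

By 2.1, for each $j\in J'$ choose $\gamma_j\in G$ close to $\gamma_j^\sigma$ at all real places simultaneously, and put $u_j=\gamma_jv_j$. If the approximation is close enough, then for each $\sigma$ the vector $-\sum_{j\in J'}\lambda_j^\sigma u_j$ still has positive coordinates in the basis indexed by $J_1$. This is condition 2.2(c).

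Now apply 2.2 to $J=J_1\cup\dots\cup J_{S+\rho}$, and put $w_j=0$ outside $J$. $\square_{2.3}$

**2.4 MAIN Claim:** Assume that $1\le a\le D$ and that $\mathcal P\subseteq\mathcal C(D)$ is a class. **Then**
$$b(\mathcal P\cup\mathcal C(a))\le32D^2\,b(\mathcal P\cup\mathcal C(a,a-1)).$$
In particular $b(1)\le32$.

Proof: Let $b'=b(\mathcal P\cup\mathcal C(a,a-1))$, which we may assume finite. Take a system of size $\le N$ and width $\ge N^{32D^2b'}$, with shapes in $\mathcal P\cup\mathcal C(a)$. Put
$$T=N^{15a},\qquad N'=N^{16D^2}.$$
The width is at least $T(N')^{b'}$. Reduce it to this number, and cut each block $x_k$ into $T$ sub-blocks $x_{k,j}$ of width $(N')^{b'}$.

Each form is a sum of at most $T^D$ components which are homogeneous in every sub-block. The shape of a component is obtained by splitting parts of the shape of the form. Set aside the components of shape $\{a\}$. These arise only from forms of shape $\{a\}$.

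The remaining components have shapes in $\mathcal P\cup\mathcal C(a,a-1)$. They form a system of size $\le NT^D\le N'$. By the definition of $b'$ and 1.3, there are embeddings $\iota_{k,j}$ of $K^N$ into the sub-blocks which make all of them round.

Fix $k$. List the original forms of shape $\{a\}$ in block $k$ as $f_1,\dots,f_N$, adding zeros if necessary. Let $f_{j,i}$ be the component of $f_i$ involving only $x_{k,j}$, composed with $\iota_{k,j}$. Obtain $w_{k,j}$ and $\gamma_{k,j}$ from 2.3, and define
$$\iota_k(y)=\big(w_{k,j}\,\iota_{k,j}\gamma_{k,j}y\big)_{j=1}^T.$$
This map is injective because some $w_{k,j}$ is nonzero. Also $q\circ\iota_k$ is a sum of multiples of $q$. So $\iota_k$ is an embedding.

Consider the restriction by the maps $\iota_k$. The components of a form which were set aside add up to a round form, by 2.3. Every other component becomes a constant times a product of powers of the forms
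$$q(w_{k,j}\gamma_{k,j}y_k)=w_{k,j}^2q(y_k),$$
so it is round too. A sum of round forms of the same multidegree is round. $\square_{2.4}$

## Section 3: Halving the Degree

Throughout this section $D$ is a fixed bound on the degree. We make forms round in the blocks near either end of the list, using $b(s)$ only for small $s$. Statements involving an infinite bound are understood as vacuous.

**3.1 Claim:** Assume that $M\ge2$ and $s\ge1$, and that a system has size $\le M$, degree $\le D$ and width $\ge M^{Db(s)}$.

**Then** it has a restriction of width $M$ with the following property. If a form $f$ of the original system has $\alpha_k\le s$ and is round in all blocks after $k$, then its restriction is round in block $k$.

Proof: We choose $\iota_1,\iota_2,\dots$ in this order. At stage $k$, consider each $f$ which has $1\le\alpha_k\le s$ and is round in all later blocks. Cancel the later blocks to obtain $g(x_1,\dots,x_k)$. Regard the earlier blocks as parameters and expand:
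$$g(\iota_1y_1,\dots,\iota_{k-1}y_{k-1},x_k)=\sum_\mu\mu(y_1,\dots,y_{k-1})\,g_\mu(x_k).$$
Here $\mu$ runs over the monomials of multidegree $(\alpha_1,\dots,\alpha_{k-1})$. The earlier blocks already have width $M$, so there are at most $M^{D-1}$ such monomials.

Over all $f$, we obtain at most $M^D$ forms $g_\mu$ of degree $\le s$ in the single block $x_k$. Apply the definition of $b(s)$ with $N=M^D$, and then reduce the width to $M$. This gives $\iota_k$ which makes every $g_\mu$ round. The restriction of each $f$ considered is then round in block $k$, whatever embeddings are chosen later. $\square_{3.1}$

**3.2 DEFINITION:** For $s$ a power of 2, define $\tau(s)=\tau_D(s)$ by
$$\tau(1)=Db(1),\qquad \tau(2s)=Db(2s)\,\tau(s)^2.$$

**3.3 Claim:** Assume that $M\ge2$, that $s$ is a power of 2, and that a system has size $\le M$ and degree $\le D$.

(1) If its width is at least $M^{\tau(s)}$, it has a restriction of width $M$ in which every form is round in all blocks $k$ with $\alpha_{\ge k}\le s$.

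(2) If its width is at least $M^{\tau(s)^2}$, we can also have roundness in all blocks $k$ with $\alpha_{\le k}\le s$.

Proof: (1) For $s=1$, use 3.1: if $\alpha_{\ge k}\le1$ and $\alpha_k\ne0$, then the form does not involve the later blocks.

To pass from $s$ to $2s$, put
$$M_1=M^{\tau(s)},\qquad M_2=M_1^{Db(2s)}.$$
The given width is at least $M^{\tau(2s)}=M_2^{\tau(s)}$. We restrict three times.

First, apply the induction hypothesis to reach width $M_2$. This finishes the work on a form $f$ unless $s<\alpha_{\ge k}\le2s$ for some $k$. For each unfinished form, let $p=p(f)$ be the largest such $k$. Then $\alpha_p\le2s$, and $f$ is now round in all blocks after $p$.

Second, apply 3.1 with $2s$ to reach width $M_1$. Each unfinished $f$ becomes round in block $p(f)$ as well.

Third, cancel the blocks $k\ge p(f)$ from each unfinished $f$, and apply the induction hypothesis to the resulting forms to reach width $M$. If $k<p$ and $\alpha_{\ge k}\le2s$, then
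$$\alpha_k+\dots+\alpha_{p-1}=\alpha_{\ge k}-\alpha_{\ge p}<s.$$
So this restriction makes $f$ round in block $k$.

(2) Apply (1) to reach width $M^{\tau(s)}$, and apply it again with the order of the blocks reversed. $\square_{3.3}$

**3.4 Conclusion:** Let $s$ be a power of 2.

(1) If $2s\le a\le D$ and $\mathcal P\subseteq\mathcal C(D)$ is a class, then
$$b(\mathcal P\cup\mathcal C(a,a-s))\le\tau(2s)^2\,b\big(\mathcal P\cup\mathcal C(a,a-2s)\cup\mathcal C(a-s)\big).$$

(2) If $2s\le D$, then
$$b(\mathcal C(2s,s))\le\tau(s)^2\,b(s).$$

Proof: In each part, let $b'$ be the last factor on the right. Given a system of size $\le N$, we apply 3.3(2) with $M=N^{b'}$ and cancel some round blocks. It suffices to check that the resulting shapes lie in the class defining $b'$.

(1) Use 3.3(2) with $2s$. Forms with shapes in $\mathcal P\cup\mathcal C(a,a-2s)$ need no cancellation. Any other form has a block $k$ with
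$$a-2s<\alpha_k\le a-s.$$
Its other parts have sum $<2s$, so it has become round in every block other than $k$. Cancelling those blocks leaves a shape in $\mathcal C(a-s)$.

(2) Use 3.3(2) with $s$. A form can fail to be round in block $k$ only if both $\alpha_{\le k}>s$ and $\alpha_{\ge k}>s$. Two such blocks $k<l$ would give
$$2s\ge\alpha_{\le k}+\alpha_{\ge l}>2s.$$
So at most one block survives cancellation, and the degree in that block is at most $s$. $\square_{3.4}$

**3.5 Discussion:** By 3.4(2), we can halve the degree once every part is at most $D/2$. Claim 2.4 lowers the largest part by only 1, so it must be used about $D/2$ times. Paying a factor $\tau(D/2)^2$ each time would be too expensive. We therefore postpone the forms whose largest part is already small, and keep them in $\mathcal P$. The factor $\tau(s)^2$ is then paid only about $D/s$ times.

## Section 4: The Main Theorem

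**4.1 DEFINITION:** For fixed $D$ and $s$ a power of 2, define $\theta(s)=\theta_D(s)$ by
$$\theta(1)=32D^2,\qquad \theta(2s)=\tau(2s)^2\,\theta(s)^2.$$

**4.2 MAIN Claim:** Assume

(a) $s$ is a power of 2 and $s\le a\le D$;

(b) $\mathcal P\subseteq\mathcal C(D)$ is a class.

**Then**
$$b(\mathcal P\cup\mathcal C(a))\le\theta(s)\,b(\mathcal P\cup\mathcal C(a,a-s)).$$

Proof: We use induction on $s$, for all $a$ and $\mathcal P$ at once. The case $s=1$ is 2.4.

Suppose the claim holds for $s$, and let $2s\le a\le D$. Put $\mathcal P'=\mathcal P\cup\mathcal C(a,a-2s)$. Then
$$
\begin{aligned}
b(\mathcal P\cup\mathcal C(a))
&\le\theta(s)\,b(\mathcal P\cup\mathcal C(a,a-s))\\
&\le\theta(s)\,\tau(2s)^2\,b(\mathcal P'\cup\mathcal C(a-s))\\
&\le\theta(s)^2\,\tau(2s)^2\,b(\mathcal P'\cup\mathcal C(a-s,a-2s)).
\end{aligned}
$$
The first inequality is the induction hypothesis, and the second is 3.4(1). The third is the induction hypothesis for $a-s$ and $\mathcal P'$.

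Since $\mathcal C(a-s,a-2s)\subseteq\mathcal P'$, the last expression equals $\theta(2s)\,b(\mathcal P')$, as required. $\square_{4.2}$

**4.3 Claim:** If $D$ is a power of 2, then $\log b(D)\le15D^3$. Consequently $b(d)\le2^{120d^3}$ for every $d\ge1$.

Proof: For $D=1$, use 2.4. Let $D=2^e$ with $e\ge1$, put $s=D/2$, and assume the bound for all smaller powers of 2.

Apply 4.2 with $a=D$ and $\mathcal P$ empty, and then apply 3.4(2). This gives
$$b(D)\le\theta(s)\,\tau(s)^2\,b(s).\tag{$*$}$$
The right side involves $b(u)$ only for powers of 2 with $u\le s$.

For these $u$ we have
$$\log\tau(u)\le20u^3+e(2u-1).$$
Indeed, $\log\tau(1)\le e+15$. For $2u\le s$, Definition 3.2 and induction give
$$\log\tau(2u)\le e+120u^3+40u^3+e(4u-2)=20(2u)^3+e(4u-1).$$

Next expand the recursion 4.1. With $u$ running over the $e-1$ powers of 2 in the interval $[2,s]$, we get
$$
\begin{aligned}
\log\theta(s)&=s(5+2e)+\sum_u\frac{2s}{u}\log\tau(u)\\
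&\le s(5+2e)+\sum_u(40su^2+4es)\\
&\le s(5+2e)+\frac{160}{3}s^3+4es(e-1).
\end{aligned}
$$

Substitute these estimates in $(*)$. Since $e\le s$,
$$
\begin{aligned}
\log b(D)&\le\Big(\frac{160}{3}+40+15\Big)s^3+s(4e^2+2e+5)\\
&\le\Big(\frac{325}{3}+11\Big)s^3<120s^3=15D^3.
\end{aligned}
$$

For general $d$, choose a power of 2 with $d\le D<2d$. Then $\log b(d)\le15D^3\le120d^3$. $\square_{4.3}$

**4.4 Theorem:** Let $K$ be a number field, let $f_1,\dots,f_r$ be forms over $K$ of positive degrees $\le d$ in $n$ variables, and let $B=2^{120d^3}$.

(1) If $m\ge1$ and $n\ge\max\{2,r,m\}^B$, there is an injective linear map $\iota:K^m\to K^n$ such that $f_i\circ\iota=0$ when $\deg f_i$ is odd, and
$$f_i(\iota x)=c_i(x_1^2+\dots+x_m^2)^{(\deg f_i)/2}\quad\text{with }c_i\in K$$
when $\deg f_i$ is even.

(2) If all the degrees are odd and $n\ge\max\{2,r,m\}^B$, the forms vanish on a common $m$-dimensional subspace of $K^n$. In particular, they have a common nontrivial zero in $K^n$ whenever
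$$n\ge(r+1)^{2^{120d^3}}.$$

(3) If all the degrees are odd, the Zariski closure of the set of common zeros in $K^n$ has codimension less than $(r+1)^B$ in $\mathbb A^n$.

Proof: (1) Regard the forms as a system with one block. Apply 4.3 and Definition 1.4 with $N=\max\{2,r,m\}$, and then reduce the width to $m$.

(2) Take the image of $\iota$.

(3) Put $n_0=(r+1)^B$. The closure $Z$ is a cone containing $0$, so we may assume $n\ge n_0$. Suppose $\dim Z\le n-n_0$. Since $K$ is infinite, we can choose $n-n_0$ linear forms over $K$ whose only common zero on $Z$ is $0$. They define a subspace of $K^n$ of dimension at least $n_0$ which contains no nontrivial common zero of the $f_i$. This contradicts (2). $\square_{4.4}$

Part (3) is Theorem 1.1 of [LSZ25] with explicit constants.
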